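\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\hght}{ht}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\opH}{H}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\stmod}{stmod}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\G}{\mathbb{G}}
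\newcommand{\Uz}{U_\zeta}
\newcommand{\uz}{u_\zeta}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\newcommand{\kos}{/\!\!/}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ideal}[1]{\langle #1 \rangle}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Tensor ideals for Frobenius--Lusztig kernels]{Support varieties and tensor ideals for \\ Frobenius--Lusztig kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U_\zeta(G_r)$ be the $r$-th Frobenius--Lusztig kernel of a quantum group at an odd $\ell$-th root of unity, over a field of very good characteristic $p>2$. We prove that support varieties of $U_\zeta(G_r)$-modules satisfy the tensor product theorem, and that they classify the thick tensor ideals of the stable module category. We identify the Balmer spectrum with the projectivized variety of pairs consisting of a nilpotent element of $\mathrm{Lie}(G)$ and an infinitesimal one-parameter subgroup of $G$ fixing it. The results hold for every $r$. Besides the usual coprimality conditions, we assume that $\ell$ exceeds the Coxeter number in type $A$, and an explicit bound depending only on the root system in the other types.
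\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Three theorems govern the support varieties of the Frobenius kernels $G_r$ of an algebraic group $G$. Suslin, Friedlander and Bendel \cite{SFB} identified the spectrum of the cohomology ring with the variety $V_r(G)$ of homomorphisms $\G_{a(r)}\to G$. They deduced that the support of a tensor product is the intersection of the supports. Finally, supports classify the thick tensor ideals of the stable module category \cite{FP,BIKP}. All three proofs restrict modules to small subalgebras, and they depend on cocommutativity.

Quantum groups have too few such subalgebras, and progress has been slower. Support varieties for the small quantum group $\uz$ were introduced by Ostrik \cite{Ost}. Boe, Kujawa and Nakano \cite{BKN} studied tensor ideals for Lusztig's quantum group over $\mathbb{C}$, and recorded the tensor product theorem for $\uz$ as an open problem. Negron and Pevtsova \cite{NP2} showed in type $A$ that the projectivized Springer resolution surjects onto the Balmer spectrum of $\uz$, and computed the spectrum in type $A_1$. For Borel subalgebras and for naturality of support, see \cite{NP1,NVY,Cou}.

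In characteristic $p$, the algebra $\uz$ is the first term of the tower of Frobenius--Lusztig kernels $\Uz(G_r)$ studied by Drupieski \cite{Dru}. For $r\geq 1$ these Hopf algebras combine the quantum and the modular difficulties. To our knowledge, neither the tensor product theorem nor a classification of tensor ideals has been available for them. In this paper we prove the analogues of all three theorems above for every $\Uz(G_r)$ (Theorem \ref{thm:main}). The role of $V_r(G)$ is played by
\[
C_r=\{(x,\nu)\in \cN\times V_r(G) : \nu \text{ fixes } x\},
\]
where $\cN$ is the nilpotent cone. In type $A$ we assume that the order $\ell$ of $\zeta$ exceeds the Coxeter number $h$. We expect this to suffice in general, but we do not prove it: in the other types we need the larger bound stated in Section \ref{sub:notation}.

\subsection{Organization}

Part of our argument resembles the method of \cite[\S\S 5.3, 6.2]{Dru}. There one views $\Uz(G_r)$ as an extension of $G_r$ by $\uz$, controls cohomology by an algebra filtration, and kills an obstruction by showing that its weights are too small for its cohomological degree. We use the same extension, and apply a weight bound derived from \cite[Proposition 6.2.2]{Dru} to a different obstruction.

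Section \ref{sec:prelim} recalls the braided coordinate algebra $\cO$, which acts naturally on every module $M$. In Section \ref{sec:counit} we show that the obstruction to splitting a truncated bar resolution of $\cO$ vanishes. It follows that $k\Lot_\cO M$ lies in the thick tensor ideal generated by $M$. Koszul complexes of natural transformations were used for a similar purpose by Negron and Pevtsova \cite{NP1}, whose $q$-regular sequences exist for the Borel subalgebra in type $A$.

In Section \ref{sec:compare} we use Frobenius contraction \cite{McG,GrK} to factor the functor $k\Lot_\cO-$ through the modules over a cocommutative differential graded (dg) Hopf algebra. Passing to an exterior algebra by way of a large central subalgebra is an idea from \cite{GK,ABG,AR}. In Section \ref{sec:dg} we determine the tensor ideals of this dg algebra by restricting to stabilizers, much as Lau \cite{Lau} does for finite groups acting on schemes. Section \ref{sec:support} contains the main theorem and an application to complexity.

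\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{sub:notation}

Let $k$ be algebraically closed of characteristic $p>2$. Let $G$ be a simple, simply-connected group over $k$, with root system $\Phi$, weight lattice $X$, and fundamental weights $\varpi_i$. Assume that $p$ is very good for $\Phi$. Then $\g=\mathrm{Lie}(G)$ is a simple self-dual $G$-module. The ideal of $\cN\subset\g$ is generated by a regular sequence $\mathbf{f}$ of homogeneous invariants. The algebra $k[\cN]$ has a good filtration, and $k[\cN]^G=k$ \cite[\S\S 7--8]{Jan}.

Put $\hght(\mu)=\langle\mu,\rho^\vee\rangle$ and $a=\max_i 2\hght(\varpi_i)$. The values of $a$ are as follows.
\[
\begin{array}{c|c|c|c|c|c|c|c|c}
A_{n-1}&B_n&C_n&D_n&E_6&E_7&E_8&F_4&G_2\\ \hline
\lfloor n^2/4\rfloor&(n-1)(n+2)&n^2&(n-2)(n+1)&42&96&270&42&10
\end{array}
\]
Let $\zeta\in k$ be a primitive $\ell$-th root of unity, where $\ell$ is odd, prime to $[X:\mathbb{Z}\Phi]$, and prime to $3$ in type $G_2$. Throughout the paper we assume that
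\begin{equation}\label{eq:hyp}
\ell>h \ \text{ if $\Phi$ has type $A$}, \qquad \ell>2a \ \text{ otherwise}.
\end{equation}
In all cases $\ell>h$. Let $\Uz$ be Lusztig's quantum group over $k$, as in \cite[\S 2.2]{Dru}. All $\Uz$-modules are taken to be integrable and of type 1.

\subsection{Frobenius--Lusztig kernels}

Fix $r\geq 0$. Let $H=\Uz(G_r)$ be the Hopf subalgebra generated by $\uz$ and the divided powers $E_i^{(p^j\ell)}$, $F_i^{(p^j\ell)}$ with $j<r$. Write $\Gamma=G_r$ and $k\Gamma=\Dist(G_r)$. The subalgebra $\uz$ is normal in $H$, the quotient is $k\Gamma$, and $H$ is free over $\uz$ \cite[Proposition 3.1.1, Lemma 5.3.1]{Dru}. We regard $\Gamma$-modules as $H$-modules, and $G$-modules as $\Uz$-modules, through the quantum Frobenius morphism.

\begin{theorem}[{\cite[Theorems 5.1.4, 5.1.5]{Dru}}]\label{thm:small}
The algebra $\opH^\bullet(\uz,k)$ is $G$-equivariantly isomorphic to $k[\cN]$, with linear functions in degree two. For each finite-dimensional $\uz$-module $M$, it acts on $\opH^\bullet(\uz,M)$ with finitely many generators.
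\end{theorem}

Under our assumptions, $\zeta^{(\lambda,\mu)}$ is a well-defined nondegenerate pairing on $X/\ell X$, and the braiding of $\Uz$-modules is given by an element $\mathsf{R}\in\uz\otimes\uz$. So the category of $H$-modules is braided, and the braiding is the flip when one factor is a $\Gamma$-module. The PBW formula for $\mathsf{R}$ shows, over $k$ just as over $\mathbb{C}$, that each leg of $\mathsf{R}_{21}\mathsf{R}$ spans $\uz$ (cf.\ \cite{Lyu}).

Write $D^b(H)$ for the bounded derived category of finite-dimensional $H$-modules. In any tensor triangulated category, $\ideal{M}$ denotes the thick tensor ideal generated by $M$. Given homogeneous graded endomorphisms $\boldsymbol{\xi}=(\xi_1,\ldots,\xi_s)$ of the unit, the Koszul object $k\kos\boldsymbol{\xi}$ is the tensor product of their cones.

\subsection{The braided coordinate algebra}

Let $k_\zeta[G]$ be the Hopf algebra of matrix coefficients of finite-dimensional $\Uz$-modules. It carries two commuting actions of $\Uz$. Let $T$ be the functor that restricts two such actions to the diagonal. The braiding makes $T$ an exact monoidal functor, and $T$ does not change underlying vector spaces.

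The braided coordinate algebra is the $\Uz$-module algebra $\cO=T(k_\zeta[G])$ \cite[\S 7.4]{Maj}. The counit $\varepsilon:\cO\to k$ is an equivariant algebra map, with kernel $\cO^+$. The algebra $\cO$ is the canonical commutative algebra in the Drinfeld center (cf.\ \cite{Dav}). Concretely, there is a Yetter--Drinfeld coaction $b\mapsto b_{-1}\otimes b_0\in\uz\otimes\cO$, built from $\mathsf{R}$, which is an algebra map and satisfies
\begin{equation}\label{eq:comm}
bb'=(b_{-1}\cdot b')\,b_0 .
\end{equation}
Put $\pi(b)=b_{-1}\varepsilon(b_0)$. Then $\pi:\cO\to\uz$ is an algebra map, it is equivariant for the adjoint action, and
\begin{equation}\label{eq:colinear}
\Delta\pi(b)=b_{-1}\otimes\pi(b_0).
\end{equation}
It is the Drinfeld map associated with $\mathsf{R}_{21}\mathsf{R}$, so it is surjective. Each $H$-module $M$ is a left $\cO$-module through $\pi$, and the action $\cO\otimes M\to M$ is $H$-linear.

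\begin{lemma}\label{lem:center}
The algebra $Z=k[G]$, with the conjugation action and trivial coaction, is a central subalgebra of $\cO$, over which $\cO$ is finitely generated and projective. If $\m\subset Z$ is the ideal of the identity, then $\pi$ induces an isomorphism $\cO/\m\cO\cong\uz$.
\end{lemma}

\begin{proof}
The element $\mathsf{R}$ acts trivially on a tensor product with a $G$-module. So $Z$ is central in both $k_\zeta[G]$ and $\cO$, and multiplication by $Z$ is the same in the two algebras. Restriction $k_\zeta[G]\to\uz^*$ is a surjection of Hopf algebras with coinvariants $Z$. By \cite{KT}, $k_\zeta[G]$ is a $\uz^*$-Galois extension of $Z$, and is finitely generated projective over $Z$. In particular $\dim\cO/\m\cO=\dim\uz$. Since $\pi$ is onto and agrees with $\varepsilon$ on $Z$, the last claim follows.
\end{proof}

\subsection{Frobenius contraction}\label{sub:contraction}

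Let $e_0\in\uz$ be the idempotent that projects onto the weights in $\ell X$. If $M$ is a $\Uz$-module, then $e_0M$ is a $G$-module on which the Chevalley divided powers $e_i^{(n)},f_i^{(n)}$ act as $E_i^{(n\ell)},F_i^{(n\ell)}$ \cite{McG,GrK}. This gives an algebra map $\Dist(G)\to e_0\Uz e_0$ that splits the quantum Frobenius morphism and carries $k\Gamma$ into $e_0He_0$.

We obtain an exact functor $c:M\mapsto e_0M$ from $H$-modules to $\Gamma$-modules, which is the identity on $\Gamma$-modules. If $W$ is a $\Gamma$-module, then in the coproducts of $E_i^{(n\ell)}$ and $F_i^{(n\ell)}$ only the divided powers with exponents divisible by $\ell$ act nontrivially on $W$. Therefore
\begin{equation}\label{eq:projection}
c(W\otimes M)=W\otimes c(M).
\end{equation}

\section{The counit of the braided coordinate algebra}\label{sec:counit}

\subsection{Algebra filtrations}\label{sub:filtration}

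Filter $k_\zeta[G]$ by placing in degree $\leq d$ the coefficients of the modules whose weights $\mu$ satisfy $2\hght(\mu)\leq d$. This is a multiplicative filtration with $k$ in degree zero. As an algebra over the quantum group of $G\times G$,
\[
\gr k_\zeta[G]\cong\bigoplus_{\lambda\in X^+}\nabla(\lambda,\lambda)
\]
with the Cartan product (cf.\ \cite[\S 29.3]{Lus}). Here $\nabla$ denotes a dual Weyl module, and the summand indexed by $\lambda$ has degree $2\hght(\lambda)$. Applying $T$, we get a filtration $\cO_{\leq d}$ of $\cO$. Every weight $\mu$ of $\cO_{\leq d}$ satisfies $|\hght(\mu)|\leq d$.

\begin{lemma}\label{lem:koszul}
If $d>an$, then $\Tor_n^{\gr\cO}(k,k)$ vanishes in internal degree $d$.
\end{lemma}

\begin{proof}
Since $T$ is exact and monoidal, it suffices to treat $\gr k_\zeta[G]$. The bar complex of this algebra is graded by $X^+$. Its dual is a sum of tensor products of Weyl modules, and the differentials are alternating sums of maps induced by the embeddings $\Delta(\mu+\mu')\to\Delta(\mu)\otimes\Delta(\mu')$.

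These embeddings, and their tensor products with identity maps, are morphisms of based modules \cite[\S\S 27.1, 27.3]{Lus}. In canonical bases their matrices therefore have entries $0$ and $1$, independently of the quantum parameter. So, as a complex of vector spaces, the bar complex is the same as for the parameter $1\in k$.

At that parameter, our algebra is the multi-homogeneous coordinate ring of the flag variety of $G\times G$ for the line bundles $(\varpi_i,\varpi_i)$. This ring is Koszul \cite{IM}, \cite[Theorem 3.5.3]{BK}. So $\Tor_n$ occurs in multidegree $\lambda$ only if $\lambda$ is a sum of $n$ fundamental weights, and then $2\hght(\lambda)\leq an$.
\end{proof}

Let $\cM$ be the category of right $\cO$-modules in $\Uz$-modules. Call a complex in $\cM$ \emph{finite free} if it is bounded and each term has the form $W\otimes\cO$, with $W$ a finite-dimensional $\Uz$-module.

Let $Q\to k$ be the bar resolution, with $Q_n=(\cO^+)^{\otimes n}\otimes\cO$. Filter $Q$ by the total degree of the factors in $\cO^+$. Each $Q_{\leq d}$ is a finite free subcomplex. The last face map lowers the filtration, so $Q_{\leq d}/Q_{\leq d-1}$ is the tensor product of $\cO$ with the degree $d$ part of the bar complex of $\gr\cO$. Lemma \ref{lem:koszul} gives
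\begin{equation}\label{eq:connective}
\opH_n(Q/Q_{\leq d})=0\qquad\text{for } n\leq d/a .
\end{equation}

\subsection{A Koszul complex}\label{sub:koszulcomplex}

Since $p$ is very good, the map $\m\to\m/\m^2$ has a $G$-equivariant section \cite[\S 9.3]{BR}. Let $V\subset\m$ be its image, and identify $V$ with $\g$. Let $\Lambda$ be the exterior algebra on a copy $\{\epsilon_v\}$ of $V$ in homological degree one, with zero differential. Put
\[
S=\Ext^\bullet_\Lambda(k,k)=S(V^*),\qquad \deg V^*=2 .
\]
Let $\cA=\cO\otimes\Lambda$ be the Koszul dg algebra, with $d\epsilon_v=v$. The maps $\varepsilon$ and $\pi$ extend to $\Uz$-equivariant maps of dg algebras
\[
\Lambda\longleftarrow\cA\longrightarrow\uz ,
\]
where $\pi(\epsilon_v)=0$. By Lemma \ref{lem:center}, the right-hand map becomes a quasi-isomorphism after localizing at $\m$. So $\Ext$ and $\Tor$ over $\cA$ between $\uz$-modules can be computed over $\uz$. We obtain an equivariant algebra map $\sigma:S\to\opH^\bullet(\uz,k)$. Note also that $\Lambda=k\Lot_\cO\cA$.

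\begin{lemma}\label{lem:pd}
The right $\cO$-module $k$ has finite projective dimension if and only if $\sigma$ is nonzero in degree two. In that case $\sigma$ is onto, and its kernel is the ideal $(\mathbf{f})$ of $\cN$. These conditions hold if $\ell>a$.
\end{lemma}

\begin{proof}
For a simple $\uz$-module $L$, put $Y_L=\Lambda\Lot_\cA L$. Then
\[
\opH_\bullet(Y_L)=\Tor_\bullet^\cO(k,L),\qquad \Ext_\Lambda^\bullet(Y_L,k)=\Ext_{\uz}^\bullet(L,k),
\]
and $S$ acts on the last space through $\sigma$. The algebra $\cO$ is finite over $Z$, so $k$ has finite projective dimension exactly when every $Y_L$ has finite-dimensional homology.

This happens exactly when every $\Ext_\Lambda^\bullet(Y_L,k)$ is finitely generated over $S$. One direction follows by induction on the dimension of the homology. For the other, $\Lambda^*$ is a shift of the Koszul object of $k$ on a basis of $V^*$, so finite generation makes $\Ext_\Lambda^\bullet(Y_L,\Lambda^*)=\opH_\bullet(Y_L)^*$ finite-dimensional.

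Since $\g$ is simple, either $\sigma$ vanishes in positive degrees, or it is the restriction map $k[\g]\to k[\cN]$ up to rescaling. The first two claims now follow from Theorem \ref{thm:small}.

Suppose $\ell>a$. By Lemma \ref{lem:koszul}, $\cO$ is generated by $\cO_{\leq a}$. So the weights of $\opH_1(Y_k)=\cO^+/(\cO^+)^2$ have height at most $a$. The simple module $V$ has a weight of height at least $\ell$. Hence the equivariant map $V=\opH_1(\Lambda)\to\opH_1(Y_k)$ is zero. Its dual is the connecting map in the exact sequence
\[
\opH_1(Y_k)^*\longrightarrow\Ext^2_\Lambda(k,k)\stackrel{\sigma}{\longrightarrow}\Ext^2_\Lambda(Y_k,k)
\]
that comes from the truncation $Y_k\to k$. So $\sigma$ is injective in degree two.
\end{proof}

\subsection{Splitting the bar resolution}

\begin{lemma}\label{lem:weights}
Let $W$ be a finite-dimensional $\Uz$-module whose weights satisfy $|\hght(\mu)|\leq b$. Then $\opH^j(\Uz,W)=0$ whenever $\ell(j-|\Phi^+|)>2b$.
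\end{lemma}

\begin{proof}
By Kempf vanishing \cite{RH} we may replace $\Uz$ by its Borel subalgebra, and then $W$ by a single weight. So it suffices to show that each weight of $\opH^j(\Uz^-,k)$ has height at least $\ell(j-|\Phi^+|)/2$.

In a fixed weight, the bar complex of $\Uz^-$ agrees with that of $\Uz^-\cap\Uz(G_s)$ for $s\gg0$. The cohomology of the latter algebra is a subquotient of the cohomology of its associated graded algebra for the PBW filtration. By \cite[Proposition 6.2.2]{Dru}, this is spanned by monomials in the following classes:
\begin{itemize}
\item square-zero classes of degree one and weight $\alpha$, one for each $\alpha\in\Phi^+$;
\item classes of degree one or two and weight $p^i\ell\alpha$, with $i\geq 0$ and $\alpha\in\Phi^+$.
\end{itemize}
A nonzero monomial of degree $j$ has at least $(j-|\Phi^+|)/2$ factors of the second kind.
\end{proof}

\begin{theorem}\label{thm:retract}
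In the derived category of $\cM$, the module $k$ is a direct summand of a finite free complex. In particular, the conditions of Lemma \ref{lem:pd} hold.
\end{theorem}

\begin{proof}
First suppose $\ell>2a$. By Lemma \ref{lem:pd}, $k$ has finite projective dimension $D$. The spaces $\Ext_\cO^\bullet(k,k)$ and $\Ext_\cO^\bullet(k,\cO)$ are finitely generated over $Z$ and killed by $\m$, so they are finite-dimensional. Let $b_0$ bound $|\hght|$ on their weights.

Put $Y=Q/Q_{\leq d}$, which is quasi-isomorphic to the cone of $Q_{\leq d}\to k$. It suffices to show that $\Hom_{D(\cM)}(k,Y)=0$ for large $d$, because then the identity of $k$ factors through $Q_{\leq d}$. Consider the spectral sequence
\[
E_2^{i,j}=\opH^i(\Uz,\Ext^j_\cO(k,Y))\Rightarrow\Hom_{D(\cM)}(k,Y[i+j]).
\]
The module $\Ext^j_\cO(k,Y)$ is finite-dimensional, and its weights satisfy $|\hght(\mu)|\leq d+b_0$. By \eqref{eq:connective} it vanishes unless $j<D-d/a$. So a nonzero term with $i+j=0$ has $i>d/a-D$. Lemma \ref{lem:weights} then forces
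\[
\ell\,(d/a-D-|\Phi^+|)\leq 2(d+b_0).
\]
This is false for large $d$, since $\ell>2a$.

Now let $G=SL_n$. Let $k_\zeta[M_n]$ be the graded algebra of quantum matrices, and put $\cO'=T(k_\zeta[M_n])$. Then $\cO=\cO'/(\delta-1)$, where the quantum determinant $\delta$ is central, invariant, and of degree $n$ \cite{PW}.

The algebra $k_\zeta[M_n]$ is an iterated Ore extension, so its bar complex has finite-dimensional homology. The same is then true of $\cO'$. Form the bar resolution $Q'$ of the counit of $\cO'$, filtered by degree as in Section \ref{sub:filtration}. Then $Q'_{\leq d}\to k$ is a quasi-isomorphism for large $d$. So $k\Lot_{\cO'}\cO$ is isomorphic to a finite free complex.

The formula $b\mapsto\varepsilon(b)s^{\deg b}$ makes the polynomial ring $k[s]$ an equivariant $\cO'$-module. Setting $s=1$ gives maps
\[
k[s]/(s^n-1)=k[s]\Lot_{\cO'}\cO\longrightarrow k\Lot_{\cO'}\cO\longrightarrow k .
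\]
The composite is split onto, because $p\nmid n$. So $k$ is a summand of the middle term.
\end{proof}

For a complex $M$ of $H$-modules, put $\Theta(M)=Q\otimes_\cO M=k\Lot_\cO M$, with the diagonal action of $H$.

\begin{corollary}\label{cor:ideal}
If $M\in D^b(H)$, then $\Theta(M)\in\ideal{M}\subseteq D^b(H)$.
\end{corollary}

\begin{proof}
We have $(W\otimes\cO)\otimes_\cO M=W\otimes M$. Apply Theorem \ref{thm:retract}.
\end{proof}

\section{Comparison with a differential graded algebra}\label{sec:compare}

\subsection{An adjoint pair}

The smash product $\Lambda\#k\Gamma$ is a cocommutative dg Hopf algebra in which the $\epsilon_v$ are primitive. Let $\cT$ be the derived category of its dg modules with finite-dimensional homology. This is a rigid symmetric tensor triangulated category, generated by the finite-dimensional $\Gamma$-modules.

Given a complex $M$ of $H$-modules, write $\iota M$ for $M$ viewed as an $H$-equivariant left $\cA$-module through $\pi$. Put
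\[
\widetilde{\Theta}(M)=\Lambda\Lot_\cA\iota M .
\]
This is an $H$-equivariant dg $\Lambda$-module. Write $\res$ for restriction along $\cA\to\Lambda$.

\begin{lemma}\label{lem:theta}
There is an isomorphism $\theta:\iota\Theta(M)\to\res\widetilde{\Theta}(M)$ in the derived category of $H$-equivariant left $\cA$-modules. In particular, $\uz$ acts trivially on the homology of $\widetilde{\Theta}(M)$.
\end{lemma}

\begin{proof}
Give $\Lambda$ the trivial coaction. Then \eqref{eq:comm} and \eqref{eq:colinear} hold for $\cA$, with the usual signs. By \eqref{eq:comm}, every equivariant right $\cA$-module is naturally an equivariant bimodule, with left action $b\cdot y=\pm(b_{-1}\cdot y)b_0$. On $\Lambda$, this left action is the one given by $\cA\to\Lambda$.

Let $P=Q\otimes_\cO\cA$, a semifree resolution of the right $\cA$-module $\Lambda$. Let $M'\to\iota M$ be an equivariant semifree resolution. We get quasi-isomorphisms of equivariant left $\cA$-modules
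\[
P\otimes_\cA\iota M\longleftarrow P\otimes_\cA M'\longrightarrow\Lambda\otimes_\cA M'=\res\widetilde{\Theta}(M).
\]
As a complex of $H$-modules, the left-hand term is $\Theta(M)$. By \eqref{eq:colinear}, the left action of $b\in\cA$ on it is
\[
b\cdot(y\otimes m)=\pm(b_{-1}\cdot y)\otimes\pi(b_0)m=\pi(b)(y\otimes m).
\]
So this term is $\iota\Theta(M)$. Finally, $\cO^+$ acts by zero on $\res\widetilde{\Theta}(M)$, and $\pi(\cO^+)$ is the augmentation ideal of $\uz$.
\end{proof}

By \eqref{eq:projection}, $\Psi=c\circ\widetilde{\Theta}$ is a functor from the derived category of $H$ to that of $\Lambda\#k\Gamma$. It preserves direct sums, so it has a right adjoint $\Xi$. By Lemma \ref{lem:theta}, applying $c$ does not change the homology of $\widetilde{\Theta}(M)$.

\begin{proposition}\label{prop:adjoint}
The functors restrict to an adjoint pair $\Psi:D^b(H)\rightleftarrows\cT:\Xi$ with the following properties.
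\begin{enumerate}
\item $\Xi(k)\cong k$.
\item $\Xi(W\otimes N)\cong W\otimes\Xi(N)$ for each finite-dimensional $\Gamma$-module $W$.
\item $\Xi\Psi(M)\cong\Theta(M)$. In particular, $\Xi\Psi(M)\in\ideal{M}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Corollary \ref{cor:ideal}, $\Psi$ maps $D^b(H)$ to $\cT$. Since $H$ is free over $\uz$, the homology of $\Psi(H)$ is $\Lambda\otimes(k\otimes_{\uz}H)=\Lambda\otimes k\Gamma$. So $\Psi(H)$ is free of rank one over $\Lambda\#k\Gamma$, on the class of $1$. By adjunction, $\Xi(N)$ has the same homology as $N$. Hence $\Xi$ maps $\cT$ to $D^b(H)$, and $\Xi(k)$ is one-dimensional. The augmentation $\Psi(k)\to k$ gives a nonzero map $k\to\Xi(k)$, which proves (1).

By \eqref{eq:projection}, $\Psi$ commutes with $W^*\otimes-$. Taking right adjoints proves (2).

The isomorphism $\theta$ is adjoint to a map $\widetilde{\Theta}(\Theta(M))\to\widetilde{\Theta}(M)$. Applying $c$ gives $\Psi\Theta(M)\to\Psi(M)$, and hence a map $\Theta(M)\to\Xi\Psi(M)$. To compute it on homology, represent a class $y$ by a map $H[j]\to\Theta(M)$. The composite $\Psi(H)[j]\to\Psi\Theta(M)\to\Psi(M)$ sends the generator $1$ to $\theta(y)$. So the map on homology is the one induced by $\theta$, and it is bijective. This proves (3).
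\end{proof}

\subsection{Cohomology}\label{sub:cohomology}

Koszul duality sends a dg module $N$ to $S\otimes N$, with the differential twisted by the action of $\Lambda$. This functor is symmetric monoidal. It identifies $\cT$ with the thick subcategory of $\Gamma$-equivariant dg $S$-modules generated by the objects $S\otimes W$, and
\[
\Hom^\bullet_\cT(W,W')=\opH^\bullet(\Gamma,S\otimes W^*\otimes W').
\]
The graded ring
\[
R=S^\Gamma\otimes\opH^{\ev}(\Gamma,k)
\]
therefore maps to $\Hom_\cT^\bullet(k,k)$. The algebra $S$ is finite over $S^\Gamma$. By \cite[Theorems 1.1, 1.5]{FS}, the ring $R$ is Noetherian, and all graded $\Hom$ spaces in $\cT$ are finitely generated $R$-modules.

Through $\Xi$, the ring $R$ also maps to $\opH^\bullet(H,k)$. For $M\in D^b(H)$, adjunction gives an isomorphism of $R$-modules
\begin{equation}\label{eq:ext}
\Ext^\bullet_H(M,k)\cong\Hom_\cT^\bullet(\Psi(M),k).
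\end{equation}
In particular, $\opH^\bullet(H,k)$ and all the $\Ext$ groups of $D^b(H)$ are finitely generated over $R$. So support varieties are defined.

\begin{proposition}\label{prop:unit}
As $R$-modules, $\opH^\bullet(H,k)\cong\Hom^\bullet_\cT(k,k\kos\mathbf{f})$.
\end{proposition}

\begin{proof}
Let $\cT_G$ be the analogue of $\cT$ with $G$ in place of $\Gamma$. The complex $\widetilde{\Theta}(k)$ can be formed $\Uz$-equivariantly. So $\Psi(k)$ and its augmentation are restricted from $\cT_G$. Let $\eta:k\to A$ be the dual of the augmentation in $\cT_G$.

By Lemma \ref{lem:pd} and Theorem \ref{thm:retract}, $\eta$ identifies $\Ext_\Lambda^\bullet(k,A)=\opH^\bullet(\uz,k)$ with $S/(\mathbf{f})=k[\cN]$. This module has a good filtration and only scalar invariants. So $\Hom^j_{\cT_G}(k,A)=0$ for $j>0$.

The cone of $k\to k\kos\mathbf{f}$ is built from objects $k[-m]$ with $m>0$. Hence $\eta$ extends to a map $k\kos\mathbf{f}\to A$. On $\Ext_\Lambda^\bullet(k,-)$ this extension induces an $S$-linear endomorphism of $S/(\mathbf{f})$ that fixes $1$, so it is an isomorphism. Now restrict to $\Gamma$ and apply \eqref{eq:ext}.
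\end{proof}

\section{Tensor ideals for the differential graded algebra}\label{sec:dg}

\subsection{Restriction to stabilizers}

Let $K\supseteq k$ be an algebraically closed field, let $x\in V\otimes K$, and let $\Gamma_x\subseteq\Gamma_K$ be the stabilizer of $x$. Consider the dg Hopf algebra $K[y]\otimes\Lambda(\epsilon)$, with $y,\epsilon$ primitive and $d\epsilon=y^p$. It is quasi-isomorphic to $K\G_{a(1)}=K[y]/(y^p)$. The assignments $y\mapsto0$ and $\epsilon\mapsto\epsilon_x$ define a tensor triangulated restriction functor
\[
x^*:\cT\longrightarrow D^b(\Gamma_x\times\G_{a(1)}).
\]
Write $\opH^{\ev}(\G_{a(1)},K)=K[t]$. Then $x^*$ sends $f\in S^\Gamma$ to $f(tx)\in K[t]$, and acts on $\opH^{\ev}(\Gamma,k)$ by restriction.

\begin{lemma}\label{lem:surjective}
Every prime tensor ideal of $\cT$ is the preimage of a prime under some $x^*$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.4]{BCHS}, a family of tensor functors that is jointly conservative on ind-completions is jointly surjective on Balmer spectra. The ind-completion of $\cT$ is the category of $S$-modules in the ind-completion of $D^b(\Gamma)$. Each evenly graded equivariant $S$-module defines an object in it. This assignment respects filtered colimits and turns short exact sequences into triangles.

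Suppose $x^*Y=0$ for all $x$. Put $B_x=K[\Gamma_K/\Gamma_x]\otimes K[t]$, an $S$-algebra through the map $(g,t)\mapsto t\,gx$. The right adjoint of $x^*$ sends the unit to an object having $B_x$ as a summand. By the projection formula, $Y\otimes B_x=0$. Each equivariant $B_x$-module $N$ is a retract of $B_x\otimes N$, so $Y\otimes N=0$ as well.

Let $S_0\subseteq S^\Gamma$ be the subalgebra of $p^r$-th powers, over which $S$ is free. Let $\q\subset S_0$ be a homogeneous prime, with graded residue field $\kappa(\q)$. Choose $K$ and $x$ so that $\q$ is the kernel of the map $S_0\to K[t]$, $f\mapsto f(tx)$.

Assume $x\neq0$. Then $S\otimes_{S_0}\kappa(\q)$ is a summand of $B=S\otimes_{S_0}K[t^{\pm1}]$, which is the coordinate ring of the $r$-th Frobenius neighborhood of the point $tx$. The equivariant map $B\to B_x[t^{-1}]$ is onto and has nilpotent kernel. So $B$ has a finite filtration by $B_x$-modules, and
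\[
Y\otimes(S\otimes_{S_0}\kappa(\q))=0 .
\]
If $x=0$, the same conclusion follows from the nilpotent kernel of $S\otimes_{S_0}k\to k$.

The graded $S_0$-modules $N$ with $Y\otimes(S\otimes_{S_0}N)=0$ are closed under filtered colimits and satisfy two-out-of-three in short exact sequences. They include every $\kappa(\q)$. By Noetherian induction they include $S_0$ (cf.\ \cite{Nee}). Hence $Y=0$.
\end{proof}

\subsection{The spectrum}

We use two results about an infinitesimal group scheme $\Gamma'$ over $K$.
\begin{enumerate}
\item If $\Gamma'$ has height at most $r$, there is a natural homeomorphism $V_r(\Gamma')\to\Spec\opH^{\ev}(\Gamma',K)$, bijective on $K$-points \cite{SFB}.
\item Balmer's comparison map $\Spc D^b(\Gamma')\to\Spec^h\opH^{\ev}(\Gamma',K)$ is a homeomorphism \cite{FP,BIKP}, \cite[\S 8]{Bal2}. Here $\Spec^h$ is the space of homogeneous primes.
\end{enumerate}
By (1), we may identify $\Spec R$ topologically with $\g\times V_r(G)$. The grading of $R$ corresponds to the action $\tau\cdot(x,\nu)=(\tau^{p^r}x,\nu(\tau\,\cdot))$ of $\G_m$. Let
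\[
\widetilde{C}_r=\{(x,\nu)\in\g\times V_r(G):\nu\text{ fixes }x\}.
\]
This is a closed cone, which we also regard as a subset of $\Spec^hR$.

\begin{theorem}\label{thm:dg}
The comparison map $\rho:\Spc\cT\to\Spec^hR$ is injective, with image $\widetilde{C}_r$.
\end{theorem}

\begin{proof}
A pair $(\nu,s)\in V_r(\Gamma_x)(K)\times K$ is a $K$-point of the cohomological variety of $\Gamma_x\times\G_{a(1)}$. By (2) it determines a prime tensor ideal, whose preimage in $\cT$ we call $\cP(x,\nu,s)$. By naturality of $\rho$, this prime does not change when $K$ is enlarged, and it maps to the homogeneous prime of the point $(sx,\nu)$. By Lemma \ref{lem:surjective}, every prime of $\cT$ has this form for some $K$. So the image of $\rho$ is $\widetilde{C}_r$.

We claim that $\cP(x,\nu,s)$ depends only on $(sx,\nu)$. If $s\neq0$, rescaling $y$ and $\epsilon$ shows that it equals $\cP(sx,\nu,1)$. If $s=0$ or $x=0$, it is the preimage of the prime given by $\nu$ under the forgetful functor $\cT\to D^b(\Gamma_K)$. This proves the claim.

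By construction, the prime is also constant along $\G_m$-orbits. Two geometric points with the same homogeneous prime lie in one $\G_m$-orbit over a common extension field. So $\rho$ is injective.
\end{proof}

\begin{corollary}\label{cor:dg}
The $R$-module $\Hom^\bullet_\cT(k,k)$ has support $\widetilde{C}_r$. If $N\in\cT$, and if the zero set of $\boldsymbol{\xi}\subset R$ lies in the support of $\Hom_\cT^\bullet(N,k)$, then $k\kos\boldsymbol{\xi}\in\ideal{N}$.
\end{corollary}

\begin{proof}
Let $\supp N\subseteq\Spc\cT$ be the Balmer support. We first show that each prime $\p$ in the support of $\Hom_\cT^\bullet(N,k)$ lies in $\rho(\supp N)$ (cf.\ \cite[\S 2]{Lau}). Let $\boldsymbol{\eta}$ generate $\p$. By Nakayama's lemma, $\Hom_\cT^\bullet(N,k\kos\boldsymbol{\eta})_\p\neq0$. So $N\otimes k\kos\boldsymbol{\eta}$ is nonzero in the central localization $\cT_\p$ of \cite{Bal2}, and any point of its support there maps to $\p$.

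For $N=k$ the reverse inclusion is clear, which gives the first claim. For the second, $\supp(k\kos\boldsymbol{\xi})$ is the preimage of the zero set of $\boldsymbol{\xi}$. Since $\rho$ is injective, this preimage lies in $\supp N$. Since $\cT$ is rigid, $k\kos\boldsymbol{\xi}\in\ideal{N}$ by \cite{Bal1}.
\end{proof}

\section{Support varieties}\label{sec:support}

\subsection{The tensor product theorem}

For $M\in D^b(H)$, let $\cV(M)\subseteq\Spec^h\opH^{\ev}(H,k)$ be the support of $\Ext_H^\bullet(M,M)$. Let $\cV_R(M)$ be its image under the finite map to $\Spec^hR$. We use the following standard properties of support in a braided category with finitely generated cohomology:
\begin{itemize}
\item $\cV(M\otimes N)\subseteq\cV(M)\cap\cV(N)$;
\item if $N\in\ideal{M}$, then $\cV(N)\subseteq\cV(M)$;
\item $\cV(k\kos\boldsymbol{\xi})$ is the zero set of $\boldsymbol{\xi}$.
\end{itemize}

\begin{proposition}\label{prop:hopkins}
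Let $M,N\in D^b(H)$. If $\cV_R(N)\subseteq\cV_R(M)$, then $N\in\ideal{M}$.
\end{proposition}

\begin{proof}
We may assume $M\neq0$. Put $E=M^*\otimes M\in\ideal{M}$. By \eqref{eq:ext}, $\cV_R(M)$ is the support of $\Hom^\bullet_\cT(\Psi(E),k)$. Choose homogeneous $\xi_1,\ldots,\xi_s\in R$ with this zero set, and put $Y_i=k\kos(\xi_1,\ldots,\xi_i)\in\cT$, with $Y_0=k$.

By Corollary \ref{cor:dg}, $Y_s\in\ideal{\Psi(E)}$. This ideal is the thick subcategory generated by the objects $W\otimes\Psi(E)$, with $W$ a finite-dimensional $\Gamma$-module. By Proposition \ref{prop:adjoint}, $\Xi(Y_s)\in\ideal{M}$.

It remains to show that $N\in\ideal{\Xi(Y_s)}$. For $Y\in\cT$, let $g_Y$ be the graded endomorphism of $N\otimes\Xi(Y)$ induced by the action of $\xi_i$ on $Y$. The objects $Y$ for which $g_Y$ is nilpotent form a thick subcategory. This subcategory contains $k$, because $\xi_i$ vanishes on $\cV_R(N)$. So it contains $Y_{i-1}$.

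The cone of $g_{Y_{i-1}}$ is $N\otimes\Xi(Y_i)$. An object lies in the thick subcategory generated by the cone of any of its nilpotent graded endomorphisms. So $N\otimes\Xi(Y_{i-1})\in\ideal{N\otimes\Xi(Y_i)}$ for each $i$. Since $N\otimes\Xi(Y_0)\cong N$, the proposition follows.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $p$ and $\ell$ be as in Section \ref{sub:notation}, let $r\geq0$, and let $H=\Uz(G_r)$.
\begin{enumerate}
\item The variety $\Proj\opH^{\ev}(H,k)$ is homeomorphic to $(C_r\setminus\{0\})/\G_m$.
\item For all finite-dimensional $H$-modules $M$ and $N$,
\[
\cV(M\otimes N)=\cV(M)\cap\cV(N).
\]
\item Support gives a bijection between the thick tensor ideals of $\stmod(H)$ and the specialization-closed subsets of $\Proj\opH^{\ev}(H,k)$. The Balmer spectrum of $\stmod(H)$ is homeomorphic to this variety.
\end{enumerate}
\end{theorem}

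\begin{proof}
Suppose that two homogeneous primes of $\opH^{\ev}(H,k)$ have the same image in $\Spec^hR$. Their Koszul objects have the same $\cV_R$. By Proposition \ref{prop:hopkins} they generate the same ideal, so they have the same $\cV$, and the two primes are equal.

Thus the finite map to $\Spec^hR$ is injective, and so is a homeomorphism onto its image. By Proposition \ref{prop:unit} and Corollary \ref{cor:dg}, the image is the zero set of $\mathbf{f}$ in $\widetilde{C}_r$, which is $C_r$. This proves (1).

For (2), choose a Koszul object $Y\in D^b(H)$ with $\cV(Y)=\cV(M)\cap\cV(N)$. By Proposition \ref{prop:hopkins}, $Y$ lies in both $\ideal{M}$ and $\ideal{N}$. Hence $Y\otimes Y\in\ideal{M\otimes N}$. Since $Y\otimes Y$ is a Koszul object with the same zero set as $Y$, we get $\cV(Y)\subseteq\cV(M\otimes N)$.

For (3), recall that $\stmod(H)$ is the quotient of $D^b(H)$ by the objects supported at the irrelevant ideal. Every nonempty closed set is the support of a Koszul object. By Proposition \ref{prop:hopkins}, a thick tensor ideal contains every object whose support lies in a finite union of supports of its members. The space is Noetherian, so these two facts give the bijection. Together with (2), they say that $\cV$ is a classifying support datum. The description of the spectrum then follows from \cite[Theorem 5.2]{Bal1}; see \cite{BKS} for the braided case.
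\end{proof}

\begin{remark}
Let $G=SL_n$. By the description of $V_r(G)$ in \cite{SFB}, $C_r$ is the variety of tuples $(x_0,\ldots,x_{r-1},x)$ of commuting matrices with $x_i^p=0$ and $x$ nilpotent.
\end{remark}

\subsection{Complexity}

The complexity of the trivial $H$-module was bounded in \cite[Theorem 6.3.1]{Dru} by $(r+1)\dim\cN$. We can now give its exact value.

\begin{corollary}
The complexity of the trivial $\Uz(G_r)$-module is $\dim C_r$, which does not depend on $\ell$. If $r=1$ and $p\geq h$, it equals $\dim G$.
\end{corollary}

\begin{proof}
The complexity is the Krull dimension of $\opH^{\ev}(H,k)$, so the first claim follows from Theorem \ref{thm:main}(1). If $p\geq h$, then $V_1(G)=\cN$, and $C_1$ is the variety of commuting pairs of nilpotent elements. This variety has dimension $\dim G$ by \cite{Pre}.
\end{proof}

\begin{thebibliography}{BCHS}

\bibitem[AR]{AR} P.~Achar and S.~Riche, \emph{Reductive groups, the loop Grassmannian, and the Springer resolution}, Invent. Math. \textbf{214} (2018).

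\bibitem[ABG]{ABG} S.~Arkhipov, R.~Bezrukavnikov, and V.~Ginzburg, \emph{Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[Ba1]{Bal1} P.~Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. \textbf{588} (2005).

\bibitem[Ba2]{Bal2} P.~Balmer, \emph{Spectra, spectra, spectra}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem[BR]{BR} P.~Bardsley and R.~W. Richardson, \emph{\'Etale slices for algebraic transformation groups in characteristic $p$}, Proc. London Math. Soc. \textbf{51} (1985).

\bibitem[BCHS]{BCHS} T.~Barthel, N.~Castellana, D.~Heard, and B.~Sanders, \emph{On surjectivity in tensor triangular geometry}, Math. Z. \textbf{308} (2024).

\bibitem[BIKP]{BIKP} D.~Benson, S.~Iyengar, H.~Krause, and J.~Pevtsova, \emph{Stratification for module categories of finite group schemes}, J. Amer. Math. Soc. \textbf{31} (2018).

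\bibitem[BKN]{BKN} B.~Boe, J.~Kujawa, and D.~Nakano, \emph{Tensor triangular geometry for quantum groups}, arXiv:1702.01289.

\bibitem[BK]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[BKS]{BKS} A.~Buan, H.~Krause, and \O.~Solberg, \emph{Support varieties: an ideal approach}, Homology Homotopy Appl. \textbf{9} (2007).

\bibitem[Co]{Cou} K.~Coulembier, \emph{On naturality of cohomological support for small quantum groups}, arXiv:2611.10519.

\bibitem[Da]{Dav} A.~Davydov, \emph{Centre of an algebra}, Adv. Math. \textbf{225} (2010).

\bibitem[Dr]{Dru} C.~M. Drupieski, \emph{Representations and cohomology for Frobenius--Lusztig kernels}, arXiv:1004.4315.

\bibitem[FP]{FP} E.~Friedlander and J.~Pevtsova, \emph{$\Pi$-supports for modules for finite group schemes}, Duke Math. J. \textbf{139} (2007).

\bibitem[FS]{FS} E.~Friedlander and A.~Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. \textbf{127} (1997).

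\bibitem[GiK]{GK} V.~Ginzburg and S.~Kumar, \emph{Cohomology of quantum groups at roots of unity}, Duke Math. J. \textbf{69} (1993).

\bibitem[GrK]{GrK} M.~Gros and M.~Kaneda, \emph{Contraction par Frobenius de $G$-modules}, Ann. Inst. Fourier \textbf{61} (2011).

\bibitem[IM]{IM} S.~P. Inamdar and V.~B. Mehta, \emph{Frobenius splitting of Schubert varieties and linear syzygies}, Amer. J. Math. \textbf{116} (1994).

\bibitem[Ja]{Jan} J.~C. Jantzen, \emph{Nilpotent orbits in representation theory}, Lie theory, Progr. Math. \textbf{228}, Birkh\"auser, 2004.

\bibitem[KT]{KT} H.~F. Kreimer and M.~Takeuchi, \emph{Hopf algebras and Galois extensions of an algebra}, Indiana Univ. Math. J. \textbf{30} (1981).

\bibitem[La]{Lau} E.~Lau, \emph{The Balmer spectrum of certain Deligne--Mumford stacks}, Compos. Math. \textbf{159} (2023).

\bibitem[Lu]{Lus} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

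\bibitem[Ly]{Lyu} V.~Lyubashenko, \emph{Invariants of $3$-manifolds and projective representations of mapping class groups via quantum groups at roots of unity}, Comm. Math. Phys. \textbf{172} (1995).

\bibitem[Ma]{Maj} S.~Majid, \emph{Foundations of quantum group theory}, Cambridge University Press, 1995.

\bibitem[Mc]{McG} K.~McGerty, \emph{Generalized $q$-Schur algebras and quantum Frobenius}, Adv. Math. \textbf{214} (2007).

\bibitem[NVY]{NVY} D.~Nakano, K.~Vashaw, and M.~Yakimov, \emph{Noncommutative tensor triangular geometry and the tensor product property for support maps}, arXiv:2008.09924.

\bibitem[Ne]{Nee} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology \textbf{31} (1992).

\bibitem[NP1]{NP1} C.~Negron and J.~Pevtsova, \emph{Hypersurface support and prime ideal spectra for stable categories}, arXiv:2101.00141.

\bibitem[NP2]{NP2} C.~Negron and J.~Pevtsova, \emph{Support theory for the small quantum group and the Springer resolution}, arXiv:2203.10764.

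\bibitem[Os]{Ost} V.~Ostrik, \emph{Support varieties for quantum groups}, Funct. Anal. Appl. \textbf{32} (1998).

\bibitem[PW]{PW} B.~Parshall and J.-P. Wang, \emph{Quantum linear groups}, Mem. Amer. Math. Soc. \textbf{89} (1991).

\bibitem[Pr]{Pre} A.~Premet, \emph{Nilpotent commuting varieties of reductive Lie algebras}, Invent. Math. \textbf{154} (2003).

\bibitem[RH]{RH} S.~Ryom-Hansen, \emph{A $q$-analogue of Kempf's vanishing theorem}, Mosc. Math. J. \textbf{3} (2003).

\bibitem[SFB]{SFB} A.~Suslin, E.~Friedlander, and C.~Bendel, \emph{Infinitesimal $1$-parameter subgroups and cohomology}, and \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. \textbf{10} (1997).

\end{thebibliography}

\end{document}
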